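\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cp}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\Fbar}{\overline{\mathbf{F}}_p}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\st}{\mathrm{start}}
\newcommand{\en}{\mathrm{end}}

\title[Density of rational surface automorphisms]{Zariski density of surface automorphisms among Cremona transformations of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

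\begin{document}

\begin{abstract}
We show that for every $d\geq 2$, the maps that lift to automorphisms of rational surfaces are Zariski dense in the variety of complex plane Cremona transformations of degree $d$. This answers a question of Cantat, D\'eserti and Xie in characteristic zero. We use the group law on a cuspidal cubic to place one rigid automorphism in each irreducible component of this variety, and we find the others $p$-adically close to it.
\end{abstract}

\maketitle

\section*{Introduction}

A birational self-map $f$ of the complex projective plane is called \emph{regularizable} if it is conjugate to an automorphism of a smooth projective surface. Such maps are exceptional within the variety $\Bir_d$ of Cremona transformations of degree $d\geq 2$. Indeed, for very general $f\in\Bir_d$ the \emph{dynamical degree} $\lambda(f)=\lim(\deg f^n)^{1/n}$ equals $d$, whereas the dynamical degree of an automorphism is an algebraic unit. Cantat, D\'eserti and Xie \cite[Introduction to Part A]{cdx} regard the regularizable maps as special points of $\Bir_d$, and they ask whether these points are Zariski dense. In this paper we show that they are.

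A count of parameters explains why the question is delicate. An irreducible component of $\Bir_d$ whose general member has $r$ base points has dimension $2r+8$, so there are $2r$ parameters up to linear conjugacy. Let $p_1^+,\dots,p_r^+$ be the base points of $f$ and $p_1^-,\dots,p_r^-$ those of $f^{-1}$. The map lifts to an automorphism if the orbit of each $p_i^-$ arrives at $p_i^+$ without first meeting a contracted curve. This amounts to exactly $2r$ equations. Their degrees grow exponentially with the lengths of the orbits, and they have many spurious solutions at which the map or its orbits degenerate. It is not clear that genuine solutions exist outside of a few special loci.

Solutions on special loci are by now plentiful. After the examples of Bedford and Kim \cite{bk1}, McMullen \cite{mcm}, Diller \cite{dil} and Uehara \cite{ueh} constructed large classes of automorphisms from maps that preserve a cubic curve, where the group law of the cubic makes the equations tractable. However, the maps that preserve an irreducible cubic through their base points form a subset of codimension at least $r-1$. Automorphisms with no invariant curve also exist \cite{bk2,les}, but as far as we know, density has not been established for any $d\geq2$. In the opposite direction, Blanc \cite{bla} and D\'eserti \cite{des} have found maps $f$ such that $T\circ f$ is not regularizable for any linear $T$.

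Our main result is the following.

\begin{theo}
\label{main}
Let $d\geq 2$ and $1\leq\lambda_0<d$. Then every irreducible component of $\Bir_d$ contains a Zariski dense set of maps $f$, defined over $\Qbar$, such that
\begin{itemize}
\item $f$ lifts to an automorphism $F$ of the blowup of $\cp^2$ at finitely many distinct points;
\item $\lambda(f)>\lambda_0$;
\item $F$ has no periodic curves.
\end{itemize}
\end{theo}

By the theorems of Gromov and Yomdin (see \cite{can}), these automorphisms have entropy $\log\lambda(f)>0$. Since they are defined over $\Qbar$, density holds over every algebraically closed field of characteristic zero. Our argument does not apply in positive characteristic. For $d=2$ the result takes a particularly concrete form.

\begin{theo}
\label{quad}
Let $J[x:y:z]=[yz:zx:xy]$. The set of $T\in\PGL_3(\C)$ for which $T\circ J$ lifts to a rational surface automorphism with positive entropy is Zariski dense in $\PGL_3(\C)$.
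\end{theo}

Theorem \ref{main} is a birational counterpart of the Zariski density of postcritically finite rational maps of $\cp^1$ (see \cite{dem}). It contrasts with the situation for endomorphisms of $\cp^2$, where postcritically finite maps are not dense \cite{gtv}.

The proof begins with a single automorphism $F$ in the given component, which we construct on a cuspidal cubic. If we perturb the underlying Cremona transformation, then the orbit of $p_i^-$ narrowly misses $p_i^+$ and afterwards shadows an orbit of $F$. Should it come near one of the exceptional curves $E_j$ over the points $p_j^+$, it is scattered in a direction that depends very sensitively on the perturbation. We use this sensitivity to steer it back to $p_i^+$. The scheme requires orbits of $F$ that return close to $E=\bigcup E_j$ without landing on it, and over $\C$ we have no way to guarantee them. Modulo a prime $p$, however, every point is periodic. So an orbit that never returns to $E$ in characteristic zero does return $p$-adically close to it. We solve our equations modulo $p$ and lift the solutions by counting dimensions, a device that Fakhruddin \cite{fak} and Xie \cite{xie} have used to produce periodic points.

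In \S\ref{types} we parametrize the components of $\Bir_d$ and give a criterion for the absence of periodic curves. In \S\ref{seed} we construct the initial automorphism and prove that it is rigid. In \S\ref{crossings} we use Nevanlinna theory to find orbits of this automorphism that meet $E$ in a prescribed way. The perturbation argument and the proofs of Theorems \ref{main} and \ref{quad} occupy \S\ref{density}.

\section{Cremona transformations of a given type}
\label{types}

Here we fix notation and collect the background that we need. General references are \cite{alb} for Cremona transformations and \cite{can} for surface automorphisms.

\subsection{Homaloidal types}
Let $\Z^{1,r}$ be the lattice with orthogonal basis $h,e_1,\dots,e_r$, where $h^2=1$ and $e_i^2=-1$. The Weyl group $W_r$ is generated by the reflections in the vectors $e_i-e_j$ and $h-e_i-e_j-e_k$. The images of these vectors under $W_r$ are called \emph{roots}. A root whose $h$-coefficient vanishes has the form $e_i-e_j$.

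By \cite[Theorem 1]{bcm}, each irreducible component of $\Bir_d$ is determined by a \emph{homaloidal type} $(d;m_1,\dots,m_r)$, where $r\geq3$, $m_j\geq 1$ and $\sum m_j=3d-3$. The component has dimension $2r+8$, and its general member has $r$ distinct base points in general position with multiplicities $m_j$. Hudson's test (see \cite[Chapter 5]{alb}) provides $w\in W_r$ such that
$$
w(h)=dh-\sum m_je_j.
$$
For the rest of the paper we fix the component, the element $w$, and a factorization of $w$ into the generating reflections.

The factorization prescribes a sequence of relabelings and quadratic transformations to be applied to an ordered $r$-tuple of points in $\cp^2$. Let $U\subset(\cp^2)^r$ be the open set of tuples such that at every stage, including the first and last, the points are distinct and no three are collinear. On the blowup of a tuple $P=(p_1^+,\dots,p_r^+)\in U$, the class $w(h)$ defines a second birational morphism to $\cp^2$, unique up to $\PGL_3$. This morphism contracts disjoint curves of classes $w(e_i)$ to distinct points $p_i^-$. We obtain a Cremona transformation $f$ of the given type, and $p_i^-$ is a base point of $f^{-1}$ with multiplicity $m_i'=w(e_i)\cdot h$. In particular
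\begin{equation}
\label{mults}
1\leq m_i'\leq d-1.
\end{equation}

Let $M$ be the variety of all such pairs $(P,f)$. It is a $\PGL_3$-bundle over $U$. Hence it is smooth and irreducible of dimension $2r+8$. It is defined over $\Q$, and its image is dense in our component of $\Bir_d$. We write $f\in M$, leaving the ordering of the base points implicit.

\subsection{Confinement and periodic curves}
We call $f\in M$ \emph{confined}, with \emph{orbit lengths} $\ell_1,\dots,\ell_r$, if for each $i$ the map $f$ is a local isomorphism at $f^k(p_i^-)$ for $0\leq k\leq\ell_i-2$, and
$$
f^{\ell_i-1}(p_i^-)=p_i^+.
$$
On the set where it is a local isomorphism, $f$ is injective and omits the values $p_j^-$. So the $\sum\ell_i$ points in these orbit segments are distinct, and $f$ lifts to an automorphism $F$ of the surface $X$ obtained by blowing them up.

Suppose that $\lambda=\lambda(f)>1$. Then $\lambda$ and $\lambda^{-1}$ are simple eigenvalues of $F^*$ on $H^{1,1}(X,\R)$, with nef eigenvectors. On the orthogonal complement of these eigenvectors, $F^*$ preserves a negative definite form (see \cite{can}).

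In the next statement, a \emph{reducible cubic} is the zero set of any cubic form that factors.

\begin{lem}
\label{curves}
Let $f$ be confined, with $\lambda(f)>1$ and all $\ell_i\geq16$. Suppose that for each $i$, the first $16$ points in the orbit of $p_i^-$ lie on no reducible cubic. Then $F$ has at most one irreducible periodic curve. If there is one, it is the strict transform of an irreducible cubic $\Gamma=f(\Gamma)$ that contains every $p_j^+$ as a smooth point.
\end{lem}

\begin{proof}
Let $Z\subset X$ be any reduced $F$-invariant curve. Every exceptional curve of $X\to\cp^2$ has an iterate that is not exceptional. Hence the non-exceptional components of $Z$ form the strict transform $\tilde\Gamma$ of a reduced plane curve $\Gamma$ of some degree $e\geq 1$. The multiplicity of $\Gamma$ takes a constant value $g_i$ along the $i$th orbit segment. Let $g=\max g_i$.

Write the nef eigenvector for $\lambda$ as $\theta=H-\sum t_zE_z$, where $H$ is the class of a line and $z$ runs over the points blown up. Since $\theta$ is orthogonal to every invariant class, we have $\theta\cdot K_X=\theta\cdot Z=0$. Thus $t_z\geq0$, $\sum t_z=3$, and
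$$
0=\theta\cdot Z\geq\theta\cdot\tilde\Gamma\geq e-3g.
$$
Since $\Gamma$ is reduced, it follows that $16g(g-1)\leq e(e-1)\leq 3g(3g-1)$. Therefore $g=1$ and $e\leq 3$, and by hypothesis $\Gamma$ is an irreducible cubic.

As $\tilde\Gamma^2\leq 9-16$, the curve $\tilde\Gamma$ is not an iterate of an exceptional curve. So $Z=\tilde\Gamma$. In particular every reduced invariant curve is irreducible, which gives uniqueness. Finally, the equation $3=\deg f(\Gamma)=3d-\sum m_jg_j$ forces $g_j=1$ for all $j$.
\end{proof}

\section{A rigid automorphism fixing a cuspidal cubic}
\label{seed}

\subsection{Construction}
We use the group law on a cubic in the manner of \cite{mcm,dil,ueh}. Since we need the resulting map to lie in $M$ and its orbits to be free of coincidences, we give the argument in full.

The smooth locus of a cuspidal cubic is an affine line. Given an affine coordinate $t$ on it, the class of a divisor supported there is determined by its degree and by the sum of the coordinates of its points. In particular there is a constant $\kappa$ such that three smooth points are collinear exactly when their coordinates sum to $\kappa$. Two cuspidal cubics with coordinates having the same $\kappa$ are related by a linear map that matches the coordinates. We fix a cuspidal cubic $C$ and a coordinate with $\kappa=1$, for instance $C=\{y=x^3\}$ and $t=x+\frac13$.

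\begin{prop}
\label{construct}
Let $n_1,\dots,n_r$ be distinct and sufficiently large integers. Then there is a confined map $f_0\in M$ with these orbit lengths such that
\begin{itemize}
\item $f_0(C)=C$, and $f_0$ acts on $C$ by $t\mapsto\delta t$ for some $0<\delta<1$;
\item the $p_i^+$ are smooth points of $C$ with nonzero coordinates, and their full orbits under $t\mapsto\delta t$ are disjoint.
\end{itemize}
\end{prop}

\begin{proof}
For $\alpha\in[0,\epsilon]^r$, let $p_j^+\in C$ be the point with coordinate $\alpha_j$. Define a homomorphism $\chi:\Z^{1,r}\to\R$ by $\chi(h)=1$ and $\chi(e_j)=\alpha_j$. On the blowup of the $p_j^+$, it computes the coordinate sum of the restriction of a divisor class to $C$. Put
$$
\delta=1/\chi(w(h)),\qquad \gamma_i=\chi(w(e_i)).
$$
At $\alpha=0$ we have $\delta=1/d$ and $\gamma_i=m_i'$. So by \eqref{mults}, for small $\epsilon$ the inequalities
\begin{equation}
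\label{ratios}
0<\delta\leq\tfrac23,\qquad\gamma_i>0,\qquad\delta<\gamma_i/\gamma_j<\delta^{-1}
\end{equation}
hold throughout $[0,\epsilon]^r$.

We claim that if $\epsilon$ is small and the $\alpha_j$ are distinct, then $(p_j^+)\in U$. Apply the prescribed quadratic transformations one at a time, and let $h',e_1',\dots,e_r'$ be the basis of $\Z^{1,r}$ at a given stage. Since $C$ is anticanonical on the blowup, it maps isomorphically to a cubic in the plane at this stage. On that cubic $\kappa=\chi(h')$, and the $r$ points have coordinates $\chi(e_i')$. The conditions defining $U$ therefore say that $\chi$ does not vanish on a certain finite list of roots. For roots with nonzero $h$-coefficient this holds when $\epsilon$ is small. For the others it holds because the $\alpha_j$ are distinct. This proves the claim.

In the last plane, the coordinate $\delta t$ has $\kappa=1$. We identify that plane with the original one so that this coordinate becomes our fixed coordinate on $C$. The result is a map $f_0\in M$ that acts on $C$ by $t\mapsto\delta t$. The point $p_i^-$ has coordinate $\delta\gamma_i$. Apart from base points, the curve contracted to $p_i^-$ meets $C$ only at $t=\gamma_i$.

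If the $n_i$ are large, then $\alpha\mapsto(\delta^{n_i}\gamma_i)_{i}$ is a continuous self-map of $[0,\epsilon]^r$. Take $\alpha$ to be a fixed point, as provided by Brouwer's theorem. Since the $n_i$ are distinct, \eqref{ratios} shows that the $\alpha_i=\delta^{n_i}\gamma_i$ are distinct, so $f_0$ is defined. The $\gamma_i$ are then distinct because the $p_i^-$ are. By \eqref{ratios} again, the numbers $\delta^k\gamma_i$, for $k\in\Z$ and $1\leq i\leq r$, are all distinct. It follows that $f_0$ is a local isomorphism at $\delta^k\gamma_i$ for $1\leq k<n_i$, and the proposition follows.
\end{proof}

We fix such an $f_0$ with all $n_i\geq16$. From now on $F:X\to X$ denotes its lift, $N=\sum n_i$, and $C\subset X$ is the strict transform of the cubic. Note that $C$ is anticanonical and $C^2=9-N$. The coordinate sum is a nonzero linear functional on $\Pic(X)$, and $F_*$ multiplies it by $\delta$. Hence
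$$
\lambda:=\lambda(f_0)=\delta^{-1}>1.
$$
By Lemma \ref{curves}, $C$ is the only periodic curve of $F$.

Let $E_i\subset X$ be the exceptional curve over $p_i^+$, and let $E=E_1\cup\dots\cup E_r$. Each $E_i$ meets $C$ transversely at one point $c_i$. The points $F^k(c_i)$ are all distinct. Consequently the curves $F^k(E_i)$ are all distinct, and $F^k(c_i)\notin E$ for $k\neq0$.

There are two fixed points on $C$: the cusp $o$, and the point $q$ where $t=0$. Neither lies on $E$.

\begin{lem}
\label{multipliers}
The eigenvalues of $DF$ are $\lambda^2,\lambda^3$ at $o$. At $q$ they are $\delta$ and $\mu:=\lambda^{N-3}$.
\end{lem}

\begin{proof}
The cotangent space of $X$ at $o$ equals that of $C$, which is spanned by $t^{-2}$ and $t^{-3}$. This gives the first assertion. If $t\mapsto\delta t$ is lifted to a line bundle of degree $e$ on $\cp^1$, then the multiplier on the fiber over $0$ is $\delta^e$ times the multiplier over $\infty$. Applying this to the pullback of $\Lambda^2T_X$ to the normalization of $C$ gives $\det DF(q)=\delta^{9-N}\lambda^5$. The eigenvalue along $C$ is $\delta$, so the other one is $\lambda^{N-3}$.
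\end{proof}

\subsection{Rigidity}
Infinitesimal deformations of the automorphisms that come from quadratic maps fixing a cuspidal cubic were studied by Grivaux \cite{gri}. For our automorphism, in any degree, we have the following.

\begin{prop}
\label{rigid}
We have $H^0(X,T_X)=0$, and $1$ is not an eigenvalue of $F^*$ on $H^1(X,T_X)$.
\end{prop}

\begin{proof}
A vector field on $X$ descends to one on $\cp^2$ that vanishes at $N$ points of $C$. The zeros of a nonzero vector field on $\cp^2$ lie in the union of a line and a point, so $H^0(X,T_X)=0$. We therefore have an $F$-equivariant exact sequence
$$
0\to H^0(C,T_X|_C)\to H^1(X,T_X(-C))\to H^1(X,T_X)\to H^1(C,T_X|_C).
$$
It remains exact when we pass to generalized eigenspaces for the eigenvalue $1$.

Let $\varpi$ be a rational two-form on $X$ with divisor $-C$. Its residue is a multiple of $dt$, so $F^*\varpi=\delta\varpi$. Contraction with $\varpi$ identifies $T_X(-C)$ with $\Omega^1_X$. It carries the generalized $1$-eigenspace of $H^1(X,T_X(-C))$ to the generalized $\delta$-eigenspace of $H^{1,1}(X)$, which has dimension one. On the other hand, $t\partial_t$ is a derivation of $\calO_C$, even at the cusp, and so defines a nonzero invariant section of $T_X|_C$. Hence the generalized $1$-eigenspace of the second term comes from the first term and maps to zero in $H^1(X,T_X)$.

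It remains to show that $1$ is not an eigenvalue on the last term. By Serre duality we may instead consider $H^0(C,\Omega^1_X|_C\otimes\omega_C)$. Since $dt$ generates $\omega_C$, a nonzero invariant element would have the form $\psi\otimes dt$ with $F^*\psi=\lambda\psi$. Let $\mathfrak m$ be the maximal ideal of $\calO_{C,o}$. The leading term of $\psi$ at $o$ is a nonzero element of $T_o^*X\otimes\mathfrak m^k/\mathfrak m^{k+1}$ for some $k\geq0$. All eigenvalues of $F^*$ on this space have the form $\lambda^j$ with $j\geq 2$, so we have a contradiction.
\end{proof}

For $f\in M$ near $f_0$, put $p_i'=f^{n_i-1}(p_i^-)$. Using an affine chart about each point $p_i^+$, define
$$
\Delta(f)=(p_1'-p_1^+,\dots,p_r'-p_r^+)\in\C^{2r}.
$$

\begin{cor}
\label{submersion}
The map $\Delta$ is a submersion at $f_0$, and the kernel of its derivative is the tangent space to the $\PGL_3$-conjugacy class of $f_0$. Some conjugate of $f_0$ is defined over $\Qbar$.
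\end{cor}

\begin{proof}
A vector in the kernel is a first order deformation of $f_0$ along which $p_i'=p_i^+$ for all $i$. Blowing up the deformed orbit segments gives a first order deformation of $X$ to which $F$ extends. Its Kodaira--Spencer class is $F$-invariant, hence zero. This means that the motion of the $N$ points is induced by a vector field on $\cp^2$. After an infinitesimal conjugation we may assume that they do not move. The extension of $F$ then differs from $F$ by a vector field on $X$, which vanishes. So the kernel is the tangent space to the conjugacy class. This has dimension $8$, and therefore $\Delta$ has rank $2r$.

It follows that the conjugacy class is open in the set of confined maps with orbit lengths $n_i$. That set is a locally closed subvariety defined over $\Q$, so the class contains an algebraic point.
\end{proof}

Henceforth we assume that $f_0$ is defined over $\Qbar$.

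\section{Orbits joining exceptional curves}
\label{crossings}

A \emph{crossing} of length $a\geq1$ is a pair of points $z,z'\in E$ such that $z'=F^a(z)$ and $F^k(z)\notin E$ for $0<k<a$. We say that it \emph{starts} at $z$ and \emph{ends} at $z'$. Since $E\cap F^{-a}(E)$ is finite, both points are algebraic. This section is devoted to the following fact.

\begin{thm}
\label{cross}
For all $i$ and $j$, there are infinitely many crossings $(z,z')\in E_i\times E_j$ such that $F^{-k}(z)\notin E$ for every $k\geq1$.
\end{thm}

Intersection numbers show that $F^a(E_i)$ meets $E_j$ for large $a$. They do not rule out that the orbit of every such intersection point meets $E$ at other times as well. To deal with this we count points without multiplicity along the unstable manifold of $q$.

By Lemma \ref{multipliers}, $q$ is a saddle point. Its stable manifold is $C\setminus\{o\}$. Its unstable manifold is the image of an injective holomorphic immersion $\phi:\C\to X$ satisfying
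$$
\phi(0)=q,\qquad F(\phi(\zeta))=\phi(\mu\zeta).
$$
This image is Zariski dense. Otherwise its closure would be an invariant curve different from $C$.

We use standard Nevanlinna theory, for which see \cite{nw}. For a smooth closed real $(1,1)$-form $\omega$ on $X$, let
$$
T_\omega(R)=\int_0^R\frac{ds}{s}\int_{|\zeta|<s}\phi^*\omega.
$$
We write $T(R)$ for this function when $\omega$ is a fixed K\"ahler form, and we put $\rho=\log\lambda/\log\mu$.

\begin{lem}
\label{growth}
For large $R$, the ratio $T(R)/R^\rho$ is bounded above and below by positive constants.
\end{lem}

\begin{proof}
By Jensen's formula, $T_\omega$ depends only on the class of $\omega$, up to a bounded function. Moreover $T_\omega(\mu R)=T_{F^*\omega}(R)$. Choose representative forms depending linearly on the class, and let $v_n\in H^{1,1}(X,\R)^*$ be the functional $[\omega]\mapsto T_\omega(\mu^n)$. Then $v_{n+1}=v_n\circ F^*+O(1)$. So the value of $v_n$ on the $\lambda$-eigenvector is a constant multiple of $\lambda^n$ up to a bounded error. On the complementary invariant subspace, the positive powers of $F^*$ are bounded, and $v_n=O(n)$. Thus
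$$
T(\mu^n)=c\lambda^n+O(n)
$$
for some $c\geq0$. If $c=0$, then $T(R)=O(\log R)$, so $\phi$ is rational. This contradicts Zariski density. Hence $c>0$, and the lemma follows because $T$ is increasing.
\end{proof}

Let $N_j(R)$ be the sum of $\log(R/|\zeta|)$ over the \emph{distinct} points $\zeta\in\phi^{-1}(E_j)$ with $|\zeta|<R$. The first main theorem gives $N_j(R)=O(R^\rho)$.

\begin{lem}
\label{lower}
There is $c>0$ such that $N_j(R)\geq cR^\rho$ for all large $R$.
\end{lem}

\begin{proof}
The curves $\Gamma_k=F^k(E_j)$, $k\geq0$, are distinct, and $\Pic(X)$ has finite rank. So there are three rational functions, multiplicatively independent modulo constants, whose divisors are supported on these curves. They are algebraically dependent. Hence there is a linear relation among their monomials, no two of which are proportional. Taking a shortest such relation and absorbing the coefficients, we get
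$$
g_0+g_1+\dots+g_m=0.
$$
Here $m\geq2$, the functions $g_1,\dots,g_m$ are linearly independent, and all zeros and poles lie on finitely many $\Gamma_k$.

The map $\psi=[g_1\circ\phi:\dots:g_m\circ\phi]:\C\to\cp^{m-1}$ is linearly nondegenerate and has finite order. For such a map and $m+1$ hyperplanes in general position, Cartan's second main theorem bounds the characteristic function by the sum of the $m+1$ counting functions truncated at level $m-1$, plus $O(\log R)$. We take the coordinate hyperplanes and the hyperplane on which the coordinates sum to zero. The map $\psi$ meets these only where $\phi$ meets one of the finitely many $\Gamma_k$. The counting function of the distinct points of $\phi^{-1}(\Gamma_k)$ is $N_j(R/\mu^k)\leq N_j(R)$. So the nonconstant function $g=g_1/g_2$ satisfies
\begin{equation}
\label{cartan}
T(R,g\circ\phi)\leq A_1N_j(R)+O(\log R)
\end{equation}
for some constant $A_1$, where the left side is the usual Nevanlinna characteristic.

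We claim that $g$ and $g\circ F$ are algebraically independent. If not, the algebraic closure of $\C(g)$ in $\C(X)$ is $F$-invariant. It defines an invariant pencil whose general member is irreducible. Some $\Gamma_k$ lies in the divisor of $g$ and hence in a member of the pencil. By invariance, every $\Gamma_k$ lies in a member. This is impossible, because the members of a pencil have only finitely many components with negative self-intersection.

The affine coordinates of a projective embedding of $X$ are therefore algebraic over $\C(g,g\circ F)$. Since $\phi$ has Zariski dense image, the elementary estimates for the characteristics of algebraically related functions give
\begin{align*}
T(R)&\leq A_2\bigl(T(R,g\circ\phi)+T(R,g\circ F\circ\phi)\bigr)+O(1)\\
&\leq 2A_2\,T(\mu R,g\circ\phi)+O(1).
\end{align*}
Now combine this with \eqref{cartan} and Lemma \ref{growth}.
\end{proof}

\begin{lem}
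\label{first}
For each $j$ there is $\zeta_0\in\C$ such that $\phi(\zeta_0)\in E_j$ and $\phi(\zeta_0/\mu^k)\notin E$ for all $k\geq1$.
\end{lem}

\begin{proof}
Suppose not. Then each $\zeta\in\phi^{-1}(E_j)$ has a predecessor $\zeta/\mu^k\in\phi^{-1}(E)$, where $k\geq1$ is as small as possible. Different points have different predecessors. Fix an integer $K$. Since $\phi$ is injective and each set $E_j\cap F^k(E)$ is finite, only finitely many $\zeta$ have $k\leq K$. Hence
$$
N_j(R)\leq\sum_{l=1}^rN_l(R/\mu^K)+O(\log R)\leq A\lambda^{-K}R^\rho+O(\log R),
$$
where $A$ does not depend on $K$. For large $K$ this contradicts Lemma \ref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}]
Take $\zeta_0$ as in Lemma \ref{first}, and let $V$ be a small neighborhood of $q$ disjoint from $E$. The curve $E_i$ meets the stable manifold of $q$ transversely at $c_i$. So the inclination lemma (see \cite{pdm}) gives an integer $k_0$ and disks $D_n\subset E_i$ shrinking to $c_i$ with the following properties.
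\begin{itemize}
\item $F^k(D_n)\subset V$ for $k_0\leq k\leq n-k_0$.
\item The holomorphic disks $F^n(D_n)$ converge to $\phi(\{|\zeta|<2|\zeta_0|\})$.
\end{itemize}
The limit disk has an isolated intersection with $E_j$ at $\phi(\zeta_0)$. By Hurwitz's theorem, for large $n$ there are points $z_n\in D_n$ with $F^n(z_n)\in E_j$ and $F^n(z_n)\to\phi(\zeta_0)$.

For $1\leq k\leq k_0$ we have
$$
F^k(z_n)\to F^k(c_i)\notin E,\qquad F^{n-k}(z_n)\to\phi(\zeta_0/\mu^k)\notin E.
$$
So for large $n$, the point $z_n$ starts a crossing of length $n$ that ends on $E_j$. In particular these points are distinct. Finally, the backward orbit of $c_i$ avoids $E$ and converges to the repelling fixed point $o\notin E$. The same is therefore true of all points close enough to $c_i$.
\end{proof}

\section{Density of confined transformations}
\label{density}

Theorem \ref{main} will follow quickly from the next result.

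\begin{thm}
\label{dense}
The confined maps that are defined over $\Qbar$ and have orbit lengths $\ell_i\geq n_i$ are Zariski dense in $M$.
\end{thm}

Choose a smooth irreducible locally closed subvariety $M_0\subset M$ of dimension $2r$, defined over $\Qbar$, that passes through $f_0$ transversely to its conjugacy class. The conjugates of the points of $M_0$ are dense in $M$, so it suffices to prove density in $M_0$. By Corollary \ref{submersion}, the restriction of $\Delta$ to $M_0$ is \'etale at $f_0$. We will shrink parameter spaces around their base points without further comment.

Using Theorem \ref{cross}, we fix the following crossings.
\begin{itemize}
\item For each $i$, a crossing $(\tau_i,\tau_i')\in E_i\times E_i$ such that the backward orbit of $\tau_i$ avoids $E$. Let $a_i$ be its length.
\item For each pair $j,l$, a crossing $(z_{jl},z_{jl}')\in E_j\times E_l$ with $z_{jl}\neq\tau_j$.
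\end{itemize}
No crossing ends at a point $\tau_i$. So none of the points $\tau_j'$, $z_{jl}$, $z_{jl}'$ is among $\tau_1,\dots,\tau_r$.

\subsection{Near misses}
Choose the affine charts in the definition of $\Delta$ so that $\tau_i$ is the direction of the vector $(0,1)$. Let $B\subset M_0\times\A^{2r}$ be defined by the equations
$$
p_i'-p_i^+=s_i\,(\sigma_i,1),\qquad 1\leq i\leq r.
$$
Then $s_1,\sigma_1,\dots,s_r,\sigma_r$ are \'etale coordinates on $B$ at the point $b_0=(f_0,0)$, and $B\to M_0$ is birational. Near $b_0$, the locus $s_1=\dots=s_r=0$ is an affine space with coordinates $\sigma_i$, on which $f$ is constantly equal to $f_0$.

Let $Y\to B$ be the blowup of $\cp^2\times B$ along the sections $f^k(p_i^-)$, for $0\leq k\leq n_i-2$ and $1\leq i\leq r$. Let $X^+$ be the blowup of $Y$ along the sections $p_i^+$, and let $X^-$ be its blowup along the sections $p_i'$. Then $f$ induces an isomorphism
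$$
\Phi:X^+\to X^-
$$
over $B$. Over $b_0$, both $X^+$ and $X^-$ are equal to $X$, and $\Phi=F$.

Away from the sections $p_i^+$ and $p_i'$, the families $X^+$, $Y$ and $X^-$ coincide. So if $(z,z')$ is a crossing of length $a$, then $f^a$ defines an isomorphism from a Zariski neighborhood of $z$ in $X^+$ to one of $z'$ in $X^-$. We call this a \emph{crossing map}.

Near $E_j$ the families $X^+$ and $X^-$ differ. Write a point of the $j$th affine chart as $p_j^++\xi(1,0)+\eta(\sigma_j,1)$. In the coordinates $(\xi,\eta)$ we have $p_j^+=(0,0)$ and $p_j'=(0,s_j)$. Near $E_j\setminus\{\tau_j\}$ we use the fiber coordinates
$$
(\xi,y),\quad y=\eta/\xi,\quad\text{on }X^+;\qquad
(\xi,x),\quad x=(\eta-s_j)/\xi,\quad\text{on }X^-.
$$
The points $(\xi,x)\in X^-$ and $(\xi,y)\in X^+$ have the same image in $Y$ if and only if
\begin{equation}
\label{glue}
\xi\,(y-x)=s_j.
\end{equation}
In that case we say that they are \emph{glued}.

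Finally, the section $p_i'$ of $Y$ lifts to a section $\st_i$ of $X^+$, and $p_i^+$ lifts to a section $\en_i$ of $X^-$. Where $s_i=0$, both lifts are equal to the point of the exceptional curve with direction $(\sigma_i,1)$. In particular, both pass through $\tau_i$.

\begin{lem}
\label{closing}
Let $b\in B(\Qbar)$ be a point at which no $s_j$ vanishes. Suppose that for each $i$ one can pass from $\st_i(b)$ to $\en_i(b)$ by alternately applying a crossing map and moving to a glued point. Then the corresponding map $f\in M_0$ is confined, with orbit lengths $\ell_i\geq n_i$.
\end{lem}

\begin{proof}
By \eqref{glue} we have $\xi\neq0$ at each gluing. Hence none of the points visited, including those in the middle of a crossing, lies on the exceptional divisor of $X^+\to Y$ or $X^-\to Y$. We thus have an orbit segment from $p_i'$ to $p_i^+$ in the fiber $Y_b$, along which the lift of $f$ is a local isomorphism.

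The map $\Phi$ sends each exceptional curve of $Y_b\to\cp^2$ to the next one in its chain, and it sends the last one in each chain to an exceptional curve of $X_b^-\to Y_b$. Our segment never lands on a curve of the latter kind, and it ends at $p_i^+$, which lies on no curve of the former kind. So it avoids all of these curves. It is therefore an orbit segment in $\cp^2$ along which $f$ is a local isomorphism.
\end{proof}

\subsection{Reduction modulo $p$}
Fix a nonzero regular function $G$ on $B$, defined over $\Qbar$. To prove Theorem \ref{dense}, we must find a point as in Lemma \ref{closing} at which $G\neq0$.

All of our data are defined over a number field. Choose a prime of this field lying over a large rational prime $p$, and let $\calO\subset\Qbar$ be the strict henselization of its local ring. This is a discrete valuation ring with residue field $\Fbar$. A bar will denote reduction. For all sufficiently large $p$ the following hold.
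\begin{itemize}
\item[(a)] The function $G$ and the constructions of the previous subsection extend over $\calO$, with the same properties. In particular $B$ is smooth over $\calO$, with \'etale coordinates $s_i,\sigma_i$.
\item[(b)] The crossings $(\tau_i,\tau_i')$ and $(z_{jl},z_{jl}')$ reduce to crossings for $\bar F$ of the same lengths.
\item[(c)] Reduction is injective on the finite set consisting of the endpoints of these crossings and the points of $E_i\cap F^{-a_i}(E_i)$, $1\leq i\leq r$.
\end{itemize}
From now on $B$ denotes an integral $\calO$-scheme, which we shrink around $\bar b_0$ as needed. Dimensions will be Krull dimensions at closed points of the special fiber, so that $\dim B=2r+1$. Since $\calO$ is excellent, the dimension formula holds and normalizations are finite.

For $a\geq1$ we have $F^a(E_i)\cdot E_j\geq0$, whereas $E_j^2=-1$. These numbers are unchanged by reduction. Therefore
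\begin{equation}
\label{finite}
\bar E\cap\bar F^a(\bar E)\ \text{ is finite for every }a\geq1.
\end{equation}
On the other hand, $\bar F$ is an automorphism defined over a finite field, so every point of $\bar X(\Fbar)$ is periodic. Hence \emph{every point of $\bar E(\Fbar)$ starts exactly one crossing and ends exactly one crossing}. Each such crossing $(z,z')$ has a crossing map, defined just as before, between neighborhoods of $z$ and $z'$ in the $\calO$-schemes $X^+$ and $X^-$. Lemma \ref{closing} and its proof apply to these crossing maps as well.

Apply the crossing map of $(\tau_i,\tau_i')$ to $\st_i$. The result is a section
$$
(\xi_i^+,x_i^+)\quad\text{of }X^-
$$
in the chart along $E_i$. In the other direction, consider the crossing that ends at $\bar\tau_i$. It starts on some curve $\bar E_{\beta(i)}$. Its starting point is not $\bar\tau_{\beta(i)}$, because $\bar\tau'_{\beta(i)}\neq\bar\tau_i$. So applying the inverse of its crossing map to $\en_i$ gives a section
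$$
(\xi_i^-,y_i^-)\quad\text{of }X^+
$$
in the chart along $E_{\beta(i)}$. The functions $\xi_i^\pm,x_i^+,y_i^-$ are regular on $B$, and the $\xi_i^\pm$ vanish at $\bar b_0$. We have no control over $\beta$, and it need not be a permutation.

\begin{lem}
\label{nocommon}
On the locus $s_1=\dots=s_r=0$, the functions $\xi_i^+$ and $\xi_i^-$ depend only on $\sigma_i$. Neither vanishes identically modulo $p$. They have no common zero in characteristic zero that reduces to $\sigma_i=0$.
\end{lem}

\begin{proof}
On this locus the crossing maps are iterates of $F$, and $\st_i=\en_i$ is the point of $E_i$ with coordinate $\sigma_i$. This gives the first assertion, and the second follows from \eqref{finite}. A common zero would be a point of $E_i\cap F^{-a_i}(E_i)$ that is congruent to $\tau_i$ and whose backward orbit meets $E$. By (c) this point would be $\tau_i$ itself, contrary to our choice of $\tau_i$.
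\end{proof}

\subsection{Independence of the scattering directions}
According to \eqref{glue}, the sections just defined are glued to
\begin{equation}
\label{scattered}
(\xi_i^+,\,x_i^++u_i)\in X^+\qquad\text{and}\qquad(\xi_i^-,\,y_i^--v_i)\in X^-,
\end{equation}
where
$$
u_i=s_i/\xi_i^+,\qquad v_i=s_{\beta(i)}/\xi_i^-.
$$
The main step in the proof is to show that these $2r$ ratios can take independent values modulo $p$ at parameters that reduce to $\bar b_0$.

\begin{prop}
\label{divisor}
There exist a normal integral scheme $B'$ of finite type over $\calO$, a birational morphism $B'\to B$, and a prime divisor $D\subset B'$ lying over $\bar b_0$, such that the $u_i$ and $v_i$ are units on $B'$ and define a finite surjective morphism from $D$ to the torus $\Gm^{2r}$ over $\Fbar$.
\end{prop}

\begin{proof}
Regard the $u_i$ and $v_i$ as coordinates on $\Gm^{2r}$. Let $I\subset B\times\Gm^{2r}$ be defined by the $2r$ equations
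$$
s_i=u_i\,\xi_i^+,\qquad s_{\beta(i)}=v_i\,\xi_i^-.
$$
It contains $\Lambda=\{\bar b_0\}\times\Gm^{2r}$. Let $I_0$ be an irreducible component of $I$ containing $\Lambda$, with its reduced structure. By Krull's theorem,
\begin{equation}
\label{krull}
\dim I_0\geq 2r+1.
\end{equation}

Let $S$ be the set of indices $j$ for which $s_j$ vanishes identically on $I_0$, and let $S'=\beta^{-1}(S)$. We claim that $S$ is empty. Let $\Sigma\subset B$ be the closure of the image of $I_0$. On $\Sigma$ we have
$$
s_i=\xi_i^+=0\quad(i\in S),\qquad\qquad\xi_i^-=0\quad(i\in S').
$$
The functions $u_i$ with $i\notin S$ and $v_i$ with $i\notin S'$ belong to the function field of $\Sigma$. Therefore
$$
\dim I_0\leq\dim\Sigma+|S|+|S'|.
$$

Now cut $\Sigma$ by the equations $s_j=0$ for $j\notin S$, and $\sigma_i=0$ for $i\notin S\cup S'$. By Lemma \ref{nocommon}, $\bar b_0$ is an isolated point of the special fiber of the resulting scheme. So the dimension $e$ of this scheme at $\bar b_0$ is at most $1$. If $S\cap S'\neq\emptyset$, then the last assertion of the same lemma gives $e=0$. Counting equations, we get
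$$
\dim\Sigma\leq e+(r-|S|)+(r-|S\cup S'|),
$$
and hence
$$
\dim I_0\leq 2r+e-|S\setminus S'|.
$$
If $S$ is nonempty, then either $S\setminus S'\neq\emptyset$ or $e=0$. Both cases contradict \eqref{krull}, so the claim is proved.

It follows that $I_0$ is birational to $\Sigma$, and that $\Sigma=B$ by \eqref{krull}. Since $\dim\Lambda=2r$, the subvariety $\Lambda$ is a divisor in $I_0$. We take $B'$ to be the normalization of $I_0$, and $D$ to be a component of the preimage of $\Lambda$ that maps onto $\Lambda$.
\end{proof}

\subsection{Closing the orbits}

\begin{proof}[Proof of Theorem \ref{dense}]
Pull all of our families back to $B'$. Near $D$, the expressions \eqref{scattered} define sections of $X^+$ and $X^-$. Functions on $B$ are constant on $D$. So over $D$, the first of these sections is a point of $\bar E_i$ whose coordinate is $u_i$ plus a constant. The second is a point of $\bar E_{\beta(i)}$ whose coordinate is a constant minus $v_i$. Choose a closed point $b'\in D$ satisfying the following conditions.
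\begin{enumerate}
\item Near $b'$, the function $p\,G\,s_1\cdots s_r$ vanishes only on $D$.
\item For each $i$, the crossing that starts at the value of the first section at $b'$ does not end at any of the points $\bar\tau_j$, $\bar z_{jl}$.
\item For each $i$, the crossing that ends at the value of the second section at $b'$ does not start at any of the points $\bar\tau_j$, $\bar z_{jl}'$.
\end{enumerate}
The first condition holds on a dense open subset of $D$, since the function is not zero. The other two exclude only finitely many values of each $u_i$ and $v_i$. So $b'$ exists.

Apply the crossing map in (2) to the first section, and the inverse of the crossing map in (3) to the second. Near $b'$ we obtain sections
$$
(\hat\xi_i^+,\hat x_i)\ \text{ of }X^-\qquad\text{and}\qquad(\hat\xi_i^-,\hat y_i)\ \text{ of }X^+,
$$
in the charts along certain curves $E_j$ and $E_l$, where $j=j(i)$ and $l=l(i)$. On $D$, the functions $\hat\xi_i^+$ and $\hat\xi_i^-$ are rational functions of $u_i$ and $v_i$ respectively. They vanish at $b'$, and by \eqref{finite} they are not identically zero.

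We join these two sections by means of the crossing $(z_{jl},z_{jl}')$. Let $\Psi_{jl}$ be its crossing map. Introduce $2r$ new variables $x_i,y_i$, and consider the $4r$ scalar equations
\begin{equation}
\label{system}
\begin{gathered}
\hat\xi_i^+\,(y_i-\hat x_i)=s_j,\qquad\hat\xi_i^-\,(\hat y_i-x_i)=s_l,\\
\Psi_{jl}(\hat\xi_i^+,y_i)=(\hat\xi_i^-,x_i),
\end{gathered}
\qquad 1\leq i\leq r.
\end{equation}
Let $b''\in B'\times\A^{2r}$ be the point over $b'$ at which $(0,y_i)=\bar z_{jl}$ and $(0,x_i)=\bar z_{jl}'$ for each $i$. The equations are defined near $b''$, and they hold at $b''$.

We claim that $b''$ is an isolated solution within $D\times\A^{2r}$. On this set all $s_j$ vanish. By (2) and (3), the factors $y_i-\hat x_i$ and $\hat y_i-x_i$ are nonzero near $b''$. So the first two equations give $\hat\xi_i^+=\hat\xi_i^-=0$. This leaves finitely many possibilities for each $u_i$ and $v_i$, and hence, by Proposition \ref{divisor}, finitely many points of $D$. The last equation then says that a fixed iterate of $\bar F$ takes $(0,y_i)\in\bar E_j$ to $(0,x_i)\in\bar E_l$. By \eqref{finite} it has finitely many solutions. This proves the claim.

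Now $B'\times\A^{2r}$ has dimension $4r+1$ at $b''$. So the solution scheme of \eqref{system} contains an integral one-dimensional subscheme passing through $b''$. By the claim, this subscheme is not contained in $D\times\A^{2r}$. By (1), the function $p\,G\,s_1\cdots s_r$ is nonzero at its generic point. That point therefore has characteristic zero, and its residue field is algebraic over $\Q$. It lies in the domains of all the charts and crossing maps that we have used, because it specializes to $b''$.

We have found a point $b\in B(\Qbar)$ at which $G$ and all the $s_j$ are nonzero. At this point, $\st_i(b)$ is joined to $\en_i(b)$ by five crossing maps separated by four gluings. Two of the gluings come from \eqref{scattered} and two from \eqref{system}. Lemma \ref{closing} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{dense} and Lemma \ref{curves}, it suffices to check that each of the following conditions holds on a nonempty Zariski open subset of $M$.
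\begin{itemize}
\item $\lambda(f)>\lambda_0$.
\item For each $i$, the first $16$ points in the orbit of $p_i^-$ are defined and lie on no reducible cubic.
\item There is no irreducible cubic $\Gamma=f(\Gamma)$ containing every $p_j^+$ as a smooth point.
\end{itemize}
For the first, we use Xie's theorem \cite{xie} that $\{f:\lambda(f)>\lambda_0\}$ is open and dense in $\Bir_d$ when $\lambda_0<d$. The second condition is open, and it holds at $f_0$.

For the third, note that once $\Gamma$ and the points $p_j^+\in\Gamma$ are given, the requirement $f(\Gamma)=\Gamma$ determines $f$ up to the stabilizer of $\Gamma$ in $\PGL_3$. Smooth, nodal and cuspidal cubics form families of dimensions $9$, $8$ and $7$, with stabilizers of dimensions $0$, $0$ and $1$. So the maps that violate the third condition form a constructible set of dimension at most $r+9<2r+8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
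The morphism $\PGL_3\times\PGL_3\to\Bir_2$ given by $(S,T)\mapsto S\circ T\circ J\circ S^{-1}$ is dominant. So the preimage of the dense set in Theorem \ref{main} is dense, and hence so is its projection to the second factor. For every $T$ in this projection, $T\circ J$ is linearly conjugate to one of the maps in Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{BCM}

\bibitem[Alb]{alb} M. Alberich-Carrami\~nana, \emph{Geometry of the plane Cremona maps}, Lecture Notes in Math. 1769, Springer, 2002.

\bibitem[BK1]{bk1} E. Bedford and K. Kim, \emph{Periodicities in linear fractional recurrences: degree growth of birational surface maps}, Michigan Math. J. 54 (2006).

\bibitem[BK2]{bk2} E. Bedford and K. Kim, \emph{Dynamics of rational surface automorphisms: linear fractional recurrences}, J. Geom. Anal. 19 (2009).

\bibitem[BCM]{bcm} C. Bisi, A. Calabri and M. Mella, \emph{On plane Cremona transformations of fixed degree}, J. Geom. Anal. 25 (2015); arXiv:1212.0996.

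\bibitem[Bla]{bla} J. Blanc, \emph{Dynamical degrees of (pseudo)-automorphisms fixing cubic hypersurfaces}, Indiana Univ. Math. J. 62 (2013).

\bibitem[Can]{can} S. Cantat, \emph{Dynamics of automorphisms of compact complex surfaces}, in Frontiers in Complex Dynamics, Princeton Univ. Press, 2014.

\bibitem[CDX]{cdx} S. Cantat, J. D\'eserti and J. Xie, \emph{Three chapters on Cremona groups}, Indiana Univ. Math. J. 70 (2021); arXiv:2007.13841.

\bibitem[DeM]{dem} L. DeMarco, \emph{Dynamical moduli spaces and elliptic curves}, Ann. Fac. Sci. Toulouse Math. 27 (2018); arXiv:1607.04471.

\bibitem[Des]{des} J. D\'eserti, \emph{On regularizable birational maps}, arXiv:2002.02658.

\bibitem[Dil]{dil} J. Diller, \emph{Cremona transformations, surface automorphisms, and plane cubics}, with an appendix by I. Dolgachev, Michigan Math. J. 60 (2011); arXiv:0811.3038.

\bibitem[Fak]{fak} N. Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003).

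\bibitem[GTV]{gtv} T. Gauthier, J. Taflin and G. Vigny, \emph{Sparsity of postcritically finite maps of $\mathbb P^k$ and beyond: a complex analytic approach}, arXiv:2305.02246.

\bibitem[Gri]{gri} J. Grivaux, \emph{Infinitesimal deformations of rational surface automorphisms}, arXiv:1210.7163.

\bibitem[Les]{les} J. Lesieutre, \emph{Tri-Coble surfaces and their automorphisms}, J. Mod. Dyn. 17 (2021).

\bibitem[McM]{mcm} C. T. McMullen, \emph{Dynamics on blowups of the projective plane}, Publ. Math. Inst. Hautes \'Etudes Sci. 105 (2007).

\bibitem[NW]{nw} J. Noguchi and J. Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Grundlehren Math. Wiss. 350, Springer, 2014.

\bibitem[PdM]{pdm} J. Palis and W. de Melo, \emph{Geometric theory of dynamical systems}, Springer, 1982.

\bibitem[Ueh]{ueh} T. Uehara, \emph{Rational surface automorphisms with positive entropy}, Ann. Inst. Fourier 66 (2016); arXiv:1009.2143.

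\bibitem[Xie]{xie} J. Xie, \emph{Periodic points of birational transformations on projective surfaces}, Duke Math. J. 164 (2015); arXiv:1106.1825.

\end{thebibliography}

\end{document}
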